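\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\G{{\mathcal G}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Bounded Orbit Equivalence of the Higher Baumslag-Solitar Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The Baumslag-Solitar groups
$$BS(p,q)=\langle x,y \mid xy^px^{-1}=y^q\rangle$$
have been classified from two points of view. On the geometric side, Farb and Mosher \cite{FM1} treated the solvable groups, and Whyte \cite{W1} proved that the higher groups, those with $1<p<q$, form one quasi-isometry class. On the measurable side, following work of Kida \cite{Ki}, Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW} recently proved that the higher groups form one measure equivalence class, and hence one orbit equivalence class. Neither statement implies the other. The first provides no invariant measure, and the second puts no bound on the cocycles. In this paper we obtain both at once.

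Two finitely generated groups are {\em boundedly orbit equivalent}, written $\Gamma_1\sim\Gamma_2$, if they have free measure preserving actions on one standard probability space such that each element of either group agrees, at almost every point, with one of finitely many elements of the other. The actions then have the same orbits, and almost every orbit gives a bilipschitz bijection $\Gamma_1\to\Gamma_2$. In particular the groups are uniformly measure equivalent in the sense of Shalom \cite{Sh}. For amenable groups a bilipschitz bijection can be averaged to give a bounded orbit equivalence \cite{Sh,MST}. In general it cannot: the free groups $F_2$ and $F_3$ are bilipschitz equivalent but not orbit equivalent \cite{Ga}.

By a {\em graph of $\Z^n$s}, $n\geq1$, we mean a finite connected graph of groups \cite{Se} with all vertex and edge groups $\Z^n$, or its fundamental group.

\begin{theorem}[Classification of Graphs of $\Z$s]\label{gen}
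A graph of $\Z$s, $\Gamma$, satisfies exactly one of the following:
\begin{enumerate}
\item $\Gamma$ is virtually $F_k\times\Z$ for some $k\geq0$.
\item $\Gamma=BS(1,q)$ with $|q|>1$.
\item $\Gamma$ is boundedly orbit equivalent to $BS(2,3)$.
\end{enumerate}
Moreover, two graphs of $\Z$s are boundedly orbit equivalent if and only if they are quasi-isometric.
\end{theorem}

\begin{corollary}[Higher Baumslag-Solitar Groups]
Any two groups $BS(p,q)$ with $1<p<q$ are boundedly orbit equivalent.
\end{corollary}

With quasi-isometry in (3), the trichotomy is the main theorem of \cite{W1}. With measure equivalence it is the classification of graphs of $\Z$s in \cite{GPTTW}. Uniform measure equivalences were previously available from commensurability \cite{CKZ} and from Forester's common lattice envelopes \cite{Fo}. Work in progress of Carette, Cornulier, Le Boudec and Tessera, reported in \cite{GPTTW}, shows that such methods cannot connect, for example, $BS(2,3)$ to $BS(3,5)$.

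Our method also applies in higher rank, where the geometric and measurable classifications differ \cite{Ca}. A graph of $\Z^n$s has a holonomy group $\Lambda\subset GL_n(\Q)$, defined up to conjugacy in \S\ref{models}. Call the graph {\em folded} if its group is nonamenable and is not $\Z^n\rtimes F$ for a free subgroup $F$ of $GL_n(\Z)$. Whyte \cite{W2} shows that folded graphs of $\Z^n$s are quasi-isometric exactly when their holonomy groups have conjugates at finite Hausdorff distance. The measurable counterpart of this condition is as follows. A map to $GL_n(\R)$ is {\em bounded} if its image is relatively compact.

\medskip
{\bf Definition} Countable subgroups $\Lambda_1$ and $\Lambda_2$ of $GL_n(\R)$ {\em shadow each other} if there are a standard probability space $(X,\nu)$ and a bounded Borel map $g:X\to GL_n(\R)$ such that:
\begin{itemize}
\item For each $\lambda\in\Lambda_1$ there is an automorphism $\sigma$ of $(X,\nu)$ for which $g(x)^{-1}\lambda g(\sigma x)$ lies in a finite subset of $\Lambda_2$.
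\item For each $\kappa\in\Lambda_2$ there is an automorphism $\sigma'$ of $(X,\nu)$ for which $g(x)\kappa g(\sigma'x)^{-1}$ lies in a finite subset of $\Lambda_1$.
\end{itemize}
The automorphisms are not required to form group actions.

\begin{theorem}[Classification of Folded Graphs of $\Z^n$s]\label{rank}
Two folded graphs of $\Z^n$s are boundedly orbit equivalent if and only if their holonomy groups shadow each other.
\end{theorem}

\subsection{Outline}

We model the Bass-Serre tree by a Borel graph with a quasi-invariant measure. In \S\ref{models} we show that if one model can be turned into another by bounded moves, in a way that balances the densities of the fibers, then the groups are boundedly orbit equivalent.

The moves are constructed in \S\ref{construct}. We first show that a folded graph can absorb any number of loops with trivial holonomy. Given two graphs, we then place models of both on a single space. Their union is, after bounded slides, a model of either graph with trivial loops added.

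In \S\ref{classify} we deduce the classification, recovering the holonomy from an orbit equivalence by the ergodic theorem. In \S\ref{other} we treat arbitrary groups quasi-isometric to $BS(2,3)$, and HNN extensions of $\Z^n$.

Several ideas are borrowed. Sliding edges in measured graphs locally modelled on the Bass-Serre tree is the strategy of \cite{GPTTW}. There the slides follow a hyperfinite subgraph of a given treeing. Here the graph is designed so that slides of bounded length suffice. Our coupling is adapted from the lattice embedding of Cornulier and Valette \cite{CV}. Hall's selection theorem is used in a related way in \cite{W1}, and averaging a bounded cocycle to get a linear map appears in \cite{MST}.

\section{The measured models}\label{models}

Null sets are discarded without comment. The relation $\sim$ is transitive. Indeed, suppose $X$ witnesses $\Gamma_1\sim\Gamma_2$ and $X'$ witnesses $\Gamma_2\sim\Gamma_3$. Let $\Gamma_2$ act diagonally on $X\times X'$, and let $\Gamma_1$ and $\Gamma_3$ act through their cocycles to $\Gamma_2$.

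\subsection{Holonomy}

Let $A$ be a graph of $\Z^n$s with group $\Gamma$. An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. Choose bases of the vertex and edge groups, let $M_e$ be the matrix of the inclusion of the edge group at $o(e)$, and put
$$i(e)=|\det M_e|,\qquad c(e)=M_eM_{\bar e}^{-1}.$$
Extend $c$ multiplicatively to paths. A {\em trivial loop} is a loop with $M_e=M_{\bar e}=1$. A {\em rose} is a graph with one vertex. If $A$ is a rose, $A^{+N}$ denotes $A$ with $N$ trivial loops added.

Fix a base vertex of $A$ and a lift $x^0$ in the Bass-Serre tree $T$. Pull $c$ back to $T$ and set $b(x)=c([x^0,x])$. Then $h(\gamma)=b(\gamma x^0)$ is a homomorphism, with $b(\gamma x)=h(\gamma)b(x)$. Its image is the {\em holonomy group} $\Lambda$.

The group $\Gamma$ acts affinely on $\R^n$ with linear part $h$, the stabilizer of $x$ acting by the translations $b(x)\Z^n$. (In the usual presentation, let the stable letters act linearly.) The {\em cell} of $\gamma$ is $C(\gamma)=\gamma\cdot[0,1)^n$. We use three facts.
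\begin{enumerate}
\item[(F1)] For $x\in\Gamma x^0$, the cells $C(\gamma)$ with $\gamma x^0=x$ are translates of $b(x)[0,1)^n$, and they tile $\R^n$.
\item[(F2)] For each $R$, only finitely many $\gamma$ have $d(x^0,\gamma x^0)\leq R$ and $|\gamma\cdot0|\leq R$.
\item[(F3)] Let $P(x,x')$ be the number of geodesics from $x$ with the same image in $A$ as $[x,x']$. Then $P(x,x')/P(x',x)=|\det c([x,x'])|$.
\end{enumerate}
The first two are immediate. For the third, let the image be $e_1\cdots e_k$. Then $P(x,x')$ is $\prod i(e_j)$, times a factor $1-1/i(e_j)$ for each $j$ with $e_j=\bar e_{j-1}$. The same correction factors occur in $P(x',x)$.

\subsection{Measured graphs}

{\bf Definition} A {\em measured graph} is a Borel graph of bounded valence, with loops and multiple edges allowed, together with a finite nonzero measure $\mu$ on its vertex set $V$ and a bounded Borel labelling $c$ of its edges by $GL_n(\R)$. We require $c(\bar e)=c(e)^{-1}$ and
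\begin{equation}\label{rn}
d\mu(t(e))=|\det c(e)|^{-1}\,d\mu(o(e))
\end{equation}
on every Borel set of edges on which $o$ and $t$ are injective. It is a {\em model} of $A$ if it has a label preserving Borel map to $A$ such that, for each $e$, exactly $i(e)$ edges over $e$ start at each vertex over $o(e)$.
\medskip

The {\em standard model} has a copy of $[0,1)$, with Lebesgue measure, over each vertex. Over an edge $e$ with $i(e)=p$ and $i(\bar e)=q$, it has an edge from $(j+s)/q$ to $(k+s)/p$ for all integers $0\leq j<q$ and $0\leq k<p$ and all $s\in[0,1)$.

Paths are taken up to backtracking. Equation (\ref{rn}) holds for paths, so the following Borel moves produce measured graphs.
\begin{itemize}
\item {\em Slide.} Choose a set of oriented edges, containing no edge together with its reverse. For each, choose a path of bounded length from its terminus which crosses none of the chosen edges. Replace the edge by its concatenation with the path. The inverse of a slide is a slide.
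\item {\em Collapse.} Choose disjoint rooted subtrees of bounded size. Collapse each to its root, regarding the other edges as paths between the surviving vertices, and restrict $\mu$ to these vertices.
\item {\em Change of gauge.} For bounded $f:V\to GL_n(\R)$, replace $c(e)$ by $f(o(e))^{-1}c(e)f(t(e))$, and $\mu$ by $|\det f|^{-1}\mu$.
\end{itemize}
Say $\G_2$ is {\em derived} from $\G_1$ if it is obtained by finitely many moves. Then $V_2\subset V_1$, and the paths of $\G_2$ are the paths of $\G_1$ with both ends in $V_2$. The two lengths of a path agree up to a bounded factor, and for some bounded $f$,
\begin{equation}\label{gauge}
c_2(\tau)=f(o(\tau))^{-1}c_1(\tau)f(t(\tau))\quad\text{for all paths $\tau$ of $\G_2$.}
\end{equation}

Suppose in addition that $\G_i$ is a model of $A_i$, and let $V_i^0$ be its set of vertices over the base vertex.

\medskip
{\bf Definition} A {\em plan} is a Borel set of paths of bounded length in $\G_1$, running from $V_1^0$ to $V_2^0$, with positive Borel weights $m$, such that:
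\begin{enumerate}
\item[(P1)] For all $v\in V_1^0$ and $w\in V_2^0$,
$$\sum_{o(\tau)=v}m(\tau)=1,\qquad\sum_{t(\tau)=w}m(\tau)\,|\det c_1(\tau)f(w)|=1.$$
\item[(P2)] View these paths as the edges of a bipartite graph $\Pi$ on the disjoint union of $V_1^0$ and $V_2^0$. The universal covers of its components have uniformly at most linear growth, and $c_1$ is bounded on the set of all paths in $\Pi$.
\end{enumerate}
Note that (P2) is automatic if the components of $\Pi$ are stars.

\begin{theorem}\label{extend}
If a model of $A_2$ is derived from a model of $A_1$, and there is a plan, then $\Gamma_1\sim\Gamma_2$.
\end{theorem}

We will first construct a fractional matching between the groups. The following lemma rounds it.

\begin{lemma}[Rounding]\label{round}
Let $\Gamma_1$ and $\Gamma_2$ be finitely generated, and let $\Sigma=\Gamma_1\times\Gamma_2$ act on a standard $\sigma$-finite measure space $\Omega$, preserving the measure. Let $Y\subset\Omega$ have finite positive measure. View $E_\omega=\{\epsilon\in\Sigma:\epsilon^{-1}\omega\in Y\}$ as a bipartite graph on $\Gamma_1\sqcup\Gamma_2$. Suppose that, uniformly in $\omega$:
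\begin{enumerate}
\item[(a)] For each $R$ there is an $R'$ such that two edges whose ends in one group are within $R$ have ends in the other group within $R'$.
\item[(b)] Balls in $E_\omega$ grow at most polynomially.
\item[(c)] There are positive weights on the edges which sum to $1$ at every vertex.
\end{enumerate}
Then $\Gamma_1\sim\Gamma_2$.
\end{lemma}

\begin{proof}
By (a), $E_\omega$ has bounded valence. By (c) and Hall's theorem, its perfect matchings form a nonempty compact subset of $\{0,1\}^\Sigma$. Let $M(\omega)$ be the lexicographically first. For $\epsilon\in E_\omega$, let $M(\omega,\epsilon)$ be the restriction of $\epsilon M(\epsilon^{-1}\omega)$ to the component of $\epsilon$.

Pick an edge $\epsilon'$ of this component with probability proportional to $\exp(-d(\epsilon,\epsilon')/k)$, where $d$ is the distance in the line graph. This is possible by (b). Let $\eta^k(\omega,\epsilon)$ be the law of $M(\omega,\epsilon')$. The family $\eta^k$ is $\Sigma$-equivariant, so it is determined by the map $y\mapsto\eta^k(y,1)$ on $Y$. Replacing $\epsilon$ by an adjacent edge changes $\eta^k$ by a factor of at most $e^{2/k}$.

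Take a weak-$*$ limit point, as $k\to\infty$, in the dual of $L^1(Y;C(\{0,1\}^\Sigma))$. It is an equivariant family of probability measures which depend only on the component. Each is supported on the perfect matchings of its component, as these are defined by countably many conditions, each on finitely many coordinates.

Choosing independently in the components gives an invariant measure on the space $\Omega'$ of pairs $(\omega,M)$, with $M$ a perfect matching of $E_\omega$. After multiplying by a Bernoulli shift, $\Sigma$ acts freely on $\Omega'$. The set $X=\{(\omega,M):1\in M\}$ has finite measure and is a fundamental domain for both $\Gamma_1$ and $\Gamma_2$. As in \cite{Fu}, we get free measure preserving actions of $\Gamma_1$ on $X\cong\Omega'/\Gamma_2$ and of $\Gamma_2$ on $X\cong\Omega'/\Gamma_1$. The elements $\gamma_1^{-1}$ and $\gamma_2^{-1}$ agree at $(\omega,M)$ exactly when $(\gamma_1,\gamma_2)\in M$. By (a), this orbit equivalence is bounded.
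\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
{\em The space.} For $v\in V_2$, let $T_i(v)$ be the tree of paths in $\G_i$ starting at $v$. The vertices of $T_2(v)$ are a bilipschitz embedded subset of $T_1(v)$. A {\em frame} at $v$ consists of isomorphisms $\alpha_i:T_i(v)\to T_i$ over $A_i$, for $i=1,2$, and a vector $z\in\R^n$. It determines the affine map
$$\Phi(\xi)=D\xi+z,\qquad D=b_1(\alpha_1\tau)\,f(t(\tau))\,b_2(\alpha_2\tau)^{-1}.$$
By (\ref{gauge}), $D$ does not depend on the vertex $\tau$ of $T_2(v)$. Identify frames which differ by moving the root along a path of $\G_2$, and let $\Omega$ be the quotient. The group $\Sigma$ acts by sending $(\alpha_1,\alpha_2,\Phi)$ to $(\gamma_1\alpha_1,\gamma_2\alpha_2,\gamma_1\Phi\gamma_2^{-1})$.

{\em The measure.} Fix a vertex $y$ of $T_2$. Each point of $\Omega$ has a unique representative whose root is sent to $y$ by $\alpha_2$. Let $\bar\mu_y$ be the sum, over the vertices $x$ of $T_1$, of the following measures on these representatives.
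\begin{itemize}
\item The vertex $v$ is distributed by $\mu_2$, restricted to the vertices with the same image in $A_1$ as $x$ and the same image in $A_2$ as $y$.
\item The maps $\alpha_1,\alpha_2$ are independent and uniform, subject to sending the root to $x$ and $y$. Here uniform refers to Haar measure on the compact group of automorphisms over $A_i$ fixing a vertex.
\item The vector $z$ is distributed by $|\det b_1(x)|^{-1}dz$.
\end{itemize}
The element $(\gamma_1,\gamma_2)$ carries $\bar\mu_y$ to $\bar\mu_{\gamma_2y}$. So invariance follows once we show that $\bar\mu_y=\bar\mu_{y'}$ for adjacent $y,y'$.

Fix $x,x'$ in $T_1$, and consider the frames for which $\alpha_1\alpha_2^{-1}$ sends $y,y'$ to $x,x'$. The segment $\alpha_2^{-1}[y,y']$ lies over an edge $\tau$ of $\G_2$, say from $v$ to $w$. The two measures give $\tau$ the weights
$$\frac{d\mu_2(v)}{P_1(x,x')P_2(y,y')|\det b_1(x)|}\qquad\text{and}\qquad\frac{d\mu_2(w)}{P_1(x',x)P_2(y',y)|\det b_1(x')|}.$$
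Given $\tau$, in both cases the $\alpha_i$ are uniform subject to their two prescribed values, and $z$ has Lebesgue measure. By (\ref{rn}) and (F3), the ratio of the second weight to the first is
$$|\det c_2(\tau)|^{-1}\cdot|\det c_1(\tau)|\cdot|\det c_2(\tau)|\cdot|\det c_1(\tau)|^{-1}=1.$$

{\em The graph.} Given $\omega$ and $(\gamma_1,\gamma_2)$, put $x=\gamma_1x_1^0$ and $y=\gamma_2x_2^0$. Let $\tau$ be the path from $\alpha_1^{-1}x$ to $\alpha_2^{-1}y$. Give $(\gamma_1,\gamma_2)$ the weight
$$m(\tau)\,\frac{\vol\bigl(C(\gamma_1)\cap\Phi C(\gamma_2)\bigr)}{\vol C(\gamma_1)},$$
where $m=0$ off the plan. Let $E_\omega$ be the set of pairs of positive weight. This is equivariant, and we put $Y=\{\omega:1\in E_\omega\}$. Since $b_1(x)^{-1}Db_2(y)=c_1(\tau)f(t(\tau))$, condition (c) of Lemma \ref{round} follows from (F1) and (P1). In particular the translates of $Y$ cover $\Omega$, so $Y$ is not null.

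If $\omega\in Y$, then $\alpha_1\alpha_2^{-1}x_2^0$ is near $x_1^0$. So $D$ is bounded, and then so is $z$. Thus $Y$ has finite measure.

For (a), we may assume that one of the edges is $1$. Let the other be $(\gamma_1,\gamma_2)$, with $\gamma_1$ bounded. Then $\gamma_2x_2^0$ is near $x_2^0$, so $C(\gamma_2)$ has bounded diameter. It meets the bounded set $\Phi^{-1}C(\gamma_1)$, so $\gamma_2$ is bounded by (F2). The other direction is the same.

For (b), consider the component of the edge $1$. By (P2), the matrices $b_1(x)$ and $Db_2(y)$ are bounded on it. So the cells $C(\gamma_1)$ and $\Phi C(\gamma_2)$ have bounded diameter and volume bounded below. A ball of radius $R$ involves $O(R)$ vertices $x$ and $y$, again by (P2), and $O(R^n)$ cells for each. Lemma \ref{round} now applies.
\end{proof}

\section{Constructing orbit equivalences}\label{construct}

We write $A\sim A'$ when the groups are boundedly orbit equivalent. We begin with the elementary properties of shadowing.

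\begin{lemma}\label{shadow}
Shadowing is an equivalence relation, and conjugate groups shadow each other. Let $H\subset GL_n(\R)$ be a closed subgroup, or a countable subgroup with the discrete topology. If $\Lambda_1,\Lambda_2\subset H$ each contain a cocompact lattice of $H$, then they shadow each other.
\end{lemma}

\begin{proof}
Constant maps $g$ handle conjugates, and $g\mapsto g^{-1}$ gives symmetry. For transitivity, use $g_{12}(x)g_{23}(y)$ on the product space. For $\lambda\in\Lambda_1$, take $(x,y)\mapsto(\sigma_\lambda x,\sigma_{\kappa(x)}y)$, where $\kappa(x)=g_{12}(x)^{-1}\lambda g_{12}(\sigma_\lambda x)$. The second condition is symmetric.

For the last statement, let $\Delta_i\subset\Lambda_i$ be the lattices. Take $X=\Delta_1\backslash H\times H/\Delta_2$ and $g(x,y)=s_1(x)s_2(y)$, where the $s_i$ are Borel sections with relatively compact image in $H$. For $\lambda\in\Lambda_1$, put $k=s_1(x)^{-1}\lambda s_1(x)$ and $\sigma(x,y)=(x,k^{-1}y)$. Then $g^{-1}\lambda(g\circ\sigma)=s_2(y)^{-1}k\,s_2(k^{-1}y)$ lies in a compact, hence finite, subset of $\Delta_2$. Again the second condition is symmetric.
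\end{proof}

In particular, a group and a subgroup of finite index shadow each other.

\begin{theorem}\label{suff}
Folded graphs of $\Z^n$s whose holonomy groups shadow each other are boundedly orbit equivalent.
\end{theorem}

This follows at once from Lemma \ref{shadow} and the next two lemmas, whose proofs occupy the rest of the section.

\begin{lemma}[Stable Roses]\label{stable}
A folded graph of $\Z^n$s is boundedly orbit equivalent to a rose $A$ with $A\sim A^{+N}$ for all $N$. The holonomy group of $A$ is conjugate to a subgroup of finite index in the original one.
\end{lemma}

\begin{lemma}[The Main Lemma]\label{main}
If the holonomy groups of roses $A_1$ and $A_2$ shadow each other, then $A_1^{+N_1}\sim A_2^{+N_2}$ for some $N_1$ and $N_2$.
\end{lemma}

\subsection{Producing trivial loops}

\begin{lemma}[Contraction]\label{contract}
Let $e$ be an edge of $A$ with distinct endpoints, and put $p=i(e)$ and $q=i(\bar e)$. Then $A\sim A'$, where $A'$ is a graph of $\Z^n$s with conjugate holonomy group, of the following shape. The edge $e$ is contracted, the other indices at $o(e)$ are multiplied by $q$ and those at $t(e)$ by $p$, and $(p-1)(q-1)$ trivial loops are added at the new vertex.
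\end{lemma}

\begin{proof}
Take $o(e)$ as base vertex. In its coordinates, the two vertex groups are the lattices $\Z^n$ and $c(e)\Z^n$. They contain the edge group with indices $p$ and $q$, so their sum contains it with index dividing $pq$. Choose a lattice $f_0\Z^n$ which contains the sum, and contains the edge group with index exactly $pq$. Use it as the new vertex group, keeping the other edge groups. This defines $A'$, and $|\det f_0|=1/q$.

In the standard model of $A$, the edges over $e$ form disjoint complete bipartite graphs, each with $q$ vertices over $o(e)$ and $p$ over $t(e)$. Collapse a spanning tree of each to a root over $o(e)$, and change gauge by $f_0$ at the roots. The remaining $pq-(p+q-1)$ edges of each become loops labelled $1$, and we have a model of $A'$. For the plan, take the paths in each spanning tree from its $q$ vertices over $o(e)$ to its root, with weight $1$.
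\end{proof}

\begin{lemma}[Covers]\label{cover}
Let $A$ be a rose, oriented so that $i(e)=1$ for every positive edge. If $A'$ is a connected $k$-fold covering graph of $A$, with the pulled back groups, then $A\sim A'$.
\end{lemma}

\begin{proof}
A model of $A'$ is also a model of $A$. Change gauge by the scalar $k^{-1/n}$, which leaves the labels alone. Each loop of $A$ permutes the vertices of $A'$, so $A'$ has a spanning tree of positive edges pointing towards its base vertex.

From each vertex of the model there is a unique lift of the tree path to the base vertex. Give these lifts weight $1$. Each of the $k$ tree paths $\tau$ has $|\det c(\tau)|^{-1}$ lifts ending at a given vertex over the base vertex. So this is a plan.
\end{proof}

Orient the edges of a rose $A$, and let $\deg A$ be the sum of $i(e)$ over the positive edges. This is the out-degree of every vertex of a model.

\begin{lemma}\label{loops}
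If a rose $A$ has a trivial loop and $\deg A\geq2$, then $A\sim A^{+N}$ for all $N$.
\end{lemma}

\begin{proof}
Put $d=\deg A$, and let $B$ be $A$ without the loop. Take $k$ copies of a model of $B$ with vertex set $W$, and join $(w,j)$ to $(w,j+1)$, for $j\in\Z/k$, by an edge labelled $1$. This is a model of $A$.

Collapse the paths from $(w,0)$ to $(w,k-1)$, with roots $(w,0)$. We are left with one loop at each vertex and $k$ parallel copies of the model of $B$. Slide the terminus of each positive edge in the last $k-1$ copies back along its parallel in the first copy, and change gauge by $k^{-1/n}$. This gives a model of $A^{+(k-1)(d-1)}$. The collapsed paths provide a plan, as in Lemma \ref{contract}.

So we may add trivial loops so as to multiply $\deg-1$ by any $k\geq1$. Doing this to both $A$ and $A^{+N}$, we reach the same rose, with $\deg-1=(d-1)(d+N-1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stable}]
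It suffices to reach a rose with a trivial loop. Its degree is at least $2$, since otherwise its group is the amenable group $\Z^{n+1}$, and so Lemma \ref{loops} applies.

Collapsing a non-loop edge with an index equal to $1$ does not change the group, so assume there are no such edges. If there is more than one vertex, apply Lemma \ref{contract} until one is left. Indices never decrease, so the last contraction creates a trivial loop.

Now suppose we start with a rose. A loop with indices $(p,q)$ can be subdivided into an edge with indices $(p,q)$ followed by one with indices $(1,1)$. Contract the first of these by Lemma \ref{contract}. If $p,q\geq2$, this creates a trivial loop. If $p=1<q$, there must be another loop, since otherwise the group is solvable. Both of its indices are multiplied by $q$, and we are in the previous case.

There remains the case where all indices are $1$. The group is then $\Z^n\rtimes F$ with $F$ free. Since it is folded, some $w\neq1$ in $F$ has trivial holonomy. By M.~Hall's theorem \cite{Ha}, $w$ belongs to a basis of a subgroup $F'$ of finite index. The group $\Z^n\rtimes F'$ is given by a rose with a trivial loop, and Lemma \ref{cover} finishes the proof.
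\end{proof}

\subsection{Absorbing edges}

\begin{lemma}\label{absorb}
Let $A$ be an oriented rose with holonomy group $\Lambda$. Let $\G$ be an oriented measured graph of constant out-degree, with labels in a finite subset of $\Lambda$, which contains an oriented model of $A$ on its whole vertex set. For all large $N$, if $N$ loops labelled $1$ are added at each vertex of $\G$, the result can be slid to a model of some $A^{+N'}$.
\end{lemma}

\begin{proof}
Call the positive edges outside the model {\em extra}, and let $a$ be the number starting at each vertex. Every word in the edges of $A$ lifts to the model, starting at any vertex. So we can slide the terminus of each extra edge $e$ along a path of bounded length labelled $c(e)^{-1}$. The extra edges are now labelled $1$, and there are still $a$ starting at each vertex.

By \cite{KST}, a Borel graph of bounded valence has a finite Borel colouring. So we can colour the extra edges with $K$ colours, in such a way that edges sharing a vertex get different colours. Add $N\geq K-a$ loops at each vertex $v$. Exactly $K-a$ colours are missing among the extra edges starting at $v$. Give each of these colours to one of the new loops at $v$. If an extra edge $e$ of that colour ends at $v$, slide the terminus of the loop along $\bar e$.

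Every vertex now has exactly one outgoing and one incoming edge of each colour. So each colour models a trivial loop. The $N-K+a$ unused loops at each vertex do as well, and we have a model of $A^{+(N+a)}$.
\end{proof}

\subsection{Joining the models}

\begin{proof}[Proof of Lemma \ref{main}]
Let $(X,\nu)$ and $g$ be as in the definition of shadowing, and put $r=|\det g|$. If $|\det|=1$ on both holonomy groups, then all the automorphisms $\sigma,\sigma'$ preserve $r$. In that case we divide $g$ by $r^{1/n}$ and assume $r=1$. Otherwise we may assume, by symmetry, that $|\det|$ is nontrivial on $\Lambda_1$.

We build a measured graph on the disjoint union of
$$V_1=X\times[0,1)\qquad\text{and}\qquad V_2=\{(x,w):0\leq w<r(x)\},$$
where $\mu$ is the product of $\nu$ and Lebesgue measure on both. Regard $g$ as a function on the vertices, and let $c'(e)=g(o(e))^{-1}c(e)g(t(e))$ be the label after changing gauge by $g$. There are four families of edges. In each, $c$ lies in a finite subset of $\Lambda_1$ and $c'$ lies in a finite subset of $\Lambda_2$.

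{\em A model of $A_1$ on $V_1$.} For each positive edge of $A_1$, with label $\lambda$, take the corresponding $\sigma$. Join $(x,w)$ to $(\sigma x,w')$, with $c=\lambda$, for every edge from $w$ to $w'$ over it in the standard model.

{\em A model of $A_2$ on $V_2$.} Rescaling $w$ identifies $(V_2,r^{-1}\mu)$ with $X\times[0,1)$. Repeat the construction, using the labels $\kappa$ of $A_2$ and the automorphisms $\sigma'$, and setting $c'=\kappa$. These edges satisfy (\ref{rn}) for $c'$ and $r^{-1}\mu$, hence also for $c$ and $\mu$.

{\em A bijection $\theta:V_1\to V_2$.} If $r=1$, take the identity, with edges labelled $1$. Otherwise choose $\lambda\in\Lambda_1$ with $\delta=|\det\lambda|\geq\sup\max(r,1/r)$, and let $\sigma$ be its automorphism. The map $J(x,w)=(\sigma x,w/\delta)$ injects $V_1$ into $V_2$ and $V_2$ into $V_1$, and multiplies $\mu$ by $\delta^{-1}$. The Cantor-Bernstein construction gives a Borel bijection $\theta$ which agrees at each point with $J$ or $J^{-1}$. Join $v$ to $\theta v$ by an edge $\theta_v$, labelled $\lambda$ or $\lambda^{-1}$ accordingly.

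{\em Transport edges.} For $x\in X$ and $-1<s<r(x)$, join $(x,s\bmod1)\in V_1$ to $(x,s\bmod r(x))\in V_2$ by an edge with $c=c'=1$. Give it the weight
$$m=\frac{|[0,r)\cap[s,s+1)|}{r},\qquad r=r(x).$$
The weights sum to $1$ at each vertex of $V_1$, and to $1/r$ at each vertex of $V_2$. To describe the components, tile $\R$ once by intervals $[a,a+r)$ and once by intervals $[b,b+1)$. Send each overlapping pair to the edge with $s=b-a$. This is a covering map from the graph of overlaps, which is a forest of linear growth, and every transport edge is in the image of such a map. Finally, add loops labelled $1$ at the vertices of $V_1$ to make the out-degree of this family constant on $V_1$.

Now collapse the edges $\theta_v$. Collapsing them to $V_1$ gives a graph $\G$ which satisfies the hypotheses of Lemma \ref{absorb} for $A_1$. Collapsing them to $V_2$ and changing gauge by $g$ gives a graph $\G'$ which satisfies them for $A_2$. If we identify $V_1$ with $V_2$ by $\theta$, then $\G'$ is just $\G$ with the gauge changed by
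$$f(v)=c(\theta_v)\,g(\theta v).$$
Add the same large number of loops to both, and apply Lemma \ref{absorb}. We get models of $A_1^{+N_1}$ and $A_2^{+N_2}$. Since slides are reversible, the second is derived from the first.

The images of the transport edges form a plan. Indeed, if $\tau$ is the image of a transport edge over $x$, then $c_1(\tau)f(t(\tau))=g(x)$, which gives (P1). The graph $\Pi$ is the graph of transport edges. On a path in $\Pi$, the label $c_1$ is $1$ except for a factor $c(\theta_v)^{\pm1}$ at each end. This gives (P2), and Theorem \ref{extend} completes the proof.
\end{proof}

\section{The classification of graphs of $\Z^n$s}\label{classify}

\subsection{Rank one}

\begin{proof}[Proof of Theorem \ref{gen}]
We use two standard facts (see \cite{W1}). An amenable graph of $\Z$s is $\Z$ or $BS(1,q)$ with $q\neq0$, and a graph of $\Z$s with $\Lambda\subset\{\pm1\}$ is virtually $F_k\times\Z$. Every nonamenable graph of $\Z$s is folded, since $GL_1(\Z)$ is finite.

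Suppose $\Gamma$ satisfies neither (1) nor (2). Then it is folded, and $\Lambda$ contains a cocompact lattice of $\R^*$. The same is true of $BS(2,3)$. Lemma \ref{shadow} and Theorem \ref{suff} give $\Gamma\sim BS(2,3)$. By \cite{W1}, groups from different cases are not quasi-isometric, so the cases are exclusive.

It remains to see that quasi-isometric groups within one case are boundedly orbit equivalent. For (3) this has been shown. The nonamenable groups in (1) have $\Lambda\subset\{\pm1\}$, so Theorem \ref{suff} applies to them, by Lemma \ref{shadow} with $H=\{\pm1\}$. The amenable ones are $\Z$, $BS(1,1)$ and $BS(1,-1)$, and the last two are equivalent by Lemma \ref{cover}. In (2), if $BS(1,q)$ and $BS(1,q')$ are quasi-isometric, then $q^k=(q')^l$ for some $k,l\geq1$ by \cite{FM1}. Lemma \ref{cover} gives $BS(1,q)\sim BS(1,q^k)\sim BS(1,q')$.
\end{proof}

\subsection{Recovering the holonomy}

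\begin{proof}[Proof of Theorem \ref{rank}]
One direction is Theorem \ref{suff}. For the other we use a theorem of Farb and Mosher \cite[\S7]{FM2}; see also \cite[\S4]{MSW}. A quasi-isometry between graphs of $\Z^n$s with bushy Bass-Serre trees maps each coset of a vertex group to within finite Hausdorff distance of such a coset. The distance depends only on the groups and the quasi-isometry constants. Our trees are bushy because the groups are nonamenable.

Let $(X,\nu)$ witness $\Gamma_1\sim\Gamma_2$. Define $\phi_x:\Gamma_1\to\Gamma_2$ by $\gamma^{-1}x=\phi_x(\gamma)^{-1}x$. These are uniformly bilipschitz bijections fixing the identity, and
$$\phi_x(\gamma\gamma')=\phi_x(\gamma)\,\phi_{\gamma^{-1}x}(\gamma').$$
Let $Z_i\cong\Z^n$ be the base vertex groups. Only finitely many cosets of vertex groups pass near the identity, and all are at finite Hausdorff distance from $Z_2$. So there is a finite set $B\ni1$ with $\phi_x(Z_1)\subset Z_2B$ for almost all $x$. The same holds for the inverse maps.

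For $z\in Z_1$, put $a_x(z)=\phi_x(z)\cdot0$ and $u_x(z)=h_2(\phi_x(z))$. Then $u_x(z)$ lies in the finite set $S=h_2(B)$, and
$$a_x(z+z')=a_x(z)+u_x(z)\,a_{z^{-1}x}(z').$$
Hence $|a_x(z)|\leq C|z|$. Now write $\phi_x(z)=z_2\beta$ with $z_2\in Z_2$ and $\beta\in B$. Then $z_2$ is within bounded distance of $a_x(z)$, and $z$ is within bounded distance of $\phi_x^{-1}(z_2)\cdot0$. The upper bound for $\phi_x^{-1}$ therefore gives $|z|\leq C|a_x(z)|+C$, after enlarging $C$.

To remove the twisting by $u$, let
$$\hat X=\{(x,s)\in X\times S: s\,u_x(z)\in S\text{ for all }z\in Z_1\}\supset X\times\{1\}.$$
The group $Z_1$ acts on $\hat X$ by $(x,s)\mapsto(z^{-1}x,s\,u_x(z))$, preserving the product of $\nu$ and counting measure. The function $s\,a_x(z)$ is an additive cocycle, bounded for each $z$. By the ergodic theorem, $s\,a_x(kz)/k$ converges almost everywhere and in $L^1$. By the cocycle identity the limit is $Z_1$-invariant, and hence additive in $z$. Taking $s=1$, we get linear maps
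$$D(x)z=\lim_{k\to\infty}a_x(kz)/k.$$
The two estimates above show that $D:X\to GL_n(\R)$ is bounded.

Fix $\gamma\in\Gamma_1$. For $z$ in a finite index subgroup of $Z_1$, the element $z'=\gamma z\gamma^{-1}$ lies in $Z_1$ and equals $h_1(\gamma)z$. Apply $\phi_x$ to $\gamma z^k=(z')^k\gamma$ and evaluate at $0$. This gives
$$h_2(\phi_x(\gamma))\,a_{\gamma^{-1}x}(kz)=a_x(kz')+O(1).$$
Dividing by $k$ and putting $g=D^{-1}$, we obtain
$$g(x)^{-1}h_1(\gamma)\,g(\gamma^{-1}x)=h_2(\phi_x(\gamma)).$$
The right side takes finitely many values, so the first shadowing condition holds with $\sigma=\gamma^{-1}$. For $\gamma_2\in\Gamma_2$, use the same identity with $\gamma=\phi_x^{-1}(\gamma_2)$. It reads $g(x)h_2(\gamma_2)g(\gamma_2^{-1}x)^{-1}=h_1(\phi_x^{-1}(\gamma_2))$, which is the second condition.
\end{proof}

\subsection{Invariant measures}

Shadowing can be expressed in more familiar terms when the holonomy is discrete. Write $G=GL_n(\R)$, and let $H_i$ be the closure of $\Lambda_i$.

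\begin{proposition}\label{measure}
If $\Lambda_1$ and $\Lambda_2$ shadow each other, there is a compactly supported probability measure $\rho$ on $G$ whose image in $G/H_2$ is $H_1$-invariant and whose image in $H_1\backslash G$ is $H_2$-invariant. The converse holds if both groups are discrete.
\end{proposition}

\begin{proof}
For the first statement take $\rho=g_*\nu$. For the converse take $X=G\times[0,1)$, with $\nu$ the product of $\rho$ and Lebesgue measure, and $g$ the first coordinate.

Given $\lambda\in\Lambda_1$, the measures $\rho$ and $\lambda\rho$ have the same image in $G/\Lambda_2$. Coupling them over this image gives decompositions $\rho=\sum\rho_\kappa=\sum\lambda^{-1}\rho_\kappa\kappa$, indexed by $\kappa\in\Lambda_2$. The sums are finite, by discreteness and compact support. Cut each $\{g\}\times[0,1)$ into intervals in two ways, using the densities of the terms of the two sums as lengths. Let $\sigma$ map the $\kappa$-th interval of the first kind over $g$ affinely to the $\kappa$-th interval of the second kind over $\lambda^{-1}g\kappa$. This verifies the first condition, and the second is symmetric.
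\end{proof}

For example, take folded roses whose holonomy groups are $SL_2(\Z[1/2])$ and its upper triangular subgroup. They are quasi-isometric by \cite{W2}. They are not boundedly orbit equivalent, because $SL_2(\R)$ preserves no probability measure on the projective line. So the last sentence of Theorem \ref{gen} fails in rank two, as one expects from \cite{Ca}.

We do not settle whether the converse in Proposition \ref{measure} holds for all holonomy groups. Nor do we classify the graphs of $\Z^n$s, $n\geq2$, which are not folded.

\section{Other applications}\label{other}

Case (3) of Theorem \ref{gen} extends to the whole quasi-isometry class.

\begin{theorem}
A finitely generated group is quasi-isometric to $BS(2,3)$ if and only if it is boundedly orbit equivalent to $BS(2,3)$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be quasi-isometric to $BS(2,3)$. By \cite[Theorem 2]{MSW}, it is the fundamental group of a finite graph $A$ of two-ended groups. Let $T$ be the Bass-Serre tree, and $i(e)$ the indices of the edge groups. Let $\Gamma'$ be the graph of $\Z$s on $A$ with $M_e=i(e)$. Its tree can be identified with $T$ over $A$, and it defines a function $b>0$ as in \S\ref{models}. By Theorem \ref{gen}, it suffices to show $\Gamma\sim\Gamma'$.

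A two-ended group has a proper isometric action on $\R$, unique up to affine conjugacy. So the actions of the vertex groups fit together, one edge at a time, to give an affine action of $\Gamma$. Define the covolume of a stabilizer to be the length of a fundamental interval divided by the order of the kernel. Passing to a subgroup multiplies the covolume by the index. So after rescaling, the stabilizer of each vertex $x$ has covolume $b(x)$.

Let $L$ be the locally compact group of pairs $(u,\Phi)$, where $u$ is an automorphism of $T$ over $A$, and $\Phi$ is an affine map of $\R$ with slope $\pm b(ux^0)$. Both groups map properly to $L$ with cocompact image. In particular $L$ is unimodular. Take $\Omega=L$, with the action $(\gamma,\gamma')\omega=\gamma\omega\gamma'^{-1}$.

Let $I$ be a fundamental interval for the stabilizer of $x^0$ in $\Gamma$. Its length $k$ is the order of the kernel. For $\omega=(u,\Phi)$, give $(\gamma,\gamma')$ the weight
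$$|\gamma I\cap\Phi C(\gamma')|\,/\,|\gamma I|\quad\text{if }\gamma x^0=u\gamma'x^0,$$
and weight $0$ otherwise. The intervals $\gamma I$ with $\gamma x^0=x$ have length $kb(x)$ and cover $\R$ $k$ times. The intervals $\Phi C(\gamma')$ with $u\gamma'x^0=x$ have length $b(x)$ and tile $\R$. So the weights sum to $1$ at every vertex.

The set $Y$ where $(1,1)$ has positive weight is open and relatively compact, and properness gives condition (a) of Lemma \ref{round}. Each component lies over one vertex of $T$ and has linear growth. Lemma \ref{round} gives $\Gamma\sim\Gamma'$.
\end{proof}

Finally, consider an HNN extension of $\Z^n$ along an isomorphism $M$ between two proper subgroups of finite index. Write the real Jordan decomposition of $M$ as $E\exp(Y)$. Here $E$ and $Y$ commute, $E$ generates a relatively compact group, and $Y$ has real eigenvalues. The Jordan form of $\exp(Y)$ is the absolute Jordan form of $M$. By \cite{FM2} and \cite{W1}, two such groups are quasi-isometric exactly when their absolute Jordan forms agree up to a real power. The same condition gives a bounded orbit equivalence.

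\begin{theorem}
Two such HNN extensions are boundedly orbit equivalent if $Y'$ is conjugate to $\alpha Y$ for some real $\alpha\neq0$.
\end{theorem}

\begin{proof}
The groups are nonamenable. They contain $\Z^{n+1}$, inside the subgroup generated by two adjacent vertex groups. A group $\Z^n\rtimes F$ with $F\subset GL_n(\Z)$ free does not contain $\Z^{n+1}$, so our groups are folded.

Let $H=\overline{\langle E\rangle}\times\exp(\R Y)$. If $Y\neq0$, both $\langle M\rangle$ and $\langle\exp(\alpha Y)\rangle$ are cocompact lattices in $H$. If $Y=0$, the trivial group is one. In either case these two groups shadow each other by Lemma \ref{shadow}. Likewise $\langle M'\rangle$ and $\langle\exp(Y')\rangle$ shadow each other. Since $\exp(Y')$ is conjugate to $\exp(\alpha Y)$, Theorem \ref{suff} applies.
\end{proof}

\end{document}
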